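\documentclass[a4paper,oneside,reqno,10pt]{amsart}
\usepackage{amssymb,dsfont,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ind}[1]{\mathds{1}_{#1}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\title[Sharp estimates for the discrete spherical maximal function]
{Sharp dimension-free estimates for the discrete\\ spherical maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\ell^p(\mathbb Z^d)$ norm of the discrete spherical maximal function over all radii is comparable to $\big(p/(p-\frac{d}{d-2})\big)^{1/p}$, with absolute constants, for all $d\ge5$ and $p>\frac d{d-2}$. Thus the theorem of Magyar, Stein and Wainger is dimension-free in its whole range, which was known only for $p\ge2$. At $p=\frac d{d-2}$ we improve Ionescu's restricted weak type estimate to a weak type estimate. We also show that the norm of the discrete maximal function over Euclidean balls is comparable to $p/(p-1)$ in every dimension.
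\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations and the main results}
Let $S_t:=\{x\in\RR^d\colon |x|=t\}$. For $d\ge5$ and $t\in\sqrt{\NN}$ consider the averages
\[
\mathcal A_t^df(x):=\frac1{|S_t\cap\ZZ^d|}\sum_{y\in S_t\cap\ZZ^d}f(x-y),\qquad x\in\ZZ^d.
\]
For a set of radii $\mathbb I$ let $\mathcal C(p,\mathbb I,S^{d-1})$ be the norm of $f\mapsto\sup_{t\in\mathbb I}|\mathcal A^d_tf|$ on $\ell^p(\ZZ^d)$. We write $\mathcal C(p,\mathbb I,B^2(d))$ for the same quantity with Euclidean balls in place of spheres.

Magyar, Stein and Wainger \cite{MSW} proved that $\mathcal C(p,\sqrt{\NN},S^{d-1})$ is finite precisely when
\[
p>p_d:=\frac d{d-2}.
\]
Mirek, Szarek and Wr\'obel \cite{MSzW1} showed that for dyadic radii and $p\ge2$ the norm is bounded independently of $d$. After the work of Niksi\'nski and Wr\'obel \cite{NW} on small radii, Hormozi, Niksi\'nski and Wr\'obel \cite{HNW} extended this to all radii, still for $p\ge2$, and left the case $p<2$ open. Our main result determines the norm, up to an absolute factor, whenever it is finite.

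\begin{theorem}\label{thm:main}
There is an absolute constant $C>0$ such that for all $d\ge5$ and $p\in(p_d,\infty)$ we have
\begin{equation}\label{eq:main}
C^{-1}\Big(\frac p{p-p_d}\Big)^{1/p}\le\mathcal C(p,\sqrt{\NN},S^{d-1})\le C\Big(\frac p{p-p_d}\Big)^{1/p}.
\end{equation}
In particular, for every $p>1$ these norms are bounded uniformly over all $d\ge5$ satisfying $p>p_d$.
\end{theorem}

The same method reaches the endpoint, and it gives the sharp order of the constant for balls.

\begin{theorem}\label{thm:weak}
There is an absolute constant $C>0$ such that for all $d\ge5$ and $f\in\ell^{p_d}(\ZZ^d)$ we have
\[
\big\|\sup_{t\in\sqrt{\NN}}|\mathcal A_t^df|\big\|_{\ell^{p_d,\infty}(\ZZ^d)}\le Cd\,\|f\|_{\ell^{p_d}(\ZZ^d)}.
\]
\end{theorem}

\begin{theorem}\label{thm:ball}
There is an absolute constant $C>0$ such that for all $d\in\NN$ and $p\in(1,\infty)$ we have
\[
C^{-1}\frac p{p-1}\le\mathcal C(p,\RR_+,B^2(d))\le C\frac p{p-1}.
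\]
\end{theorem}

A few comments on these results are in order.
\begin{enumerate}[label*={\arabic*}.]
\item If $d\ge3p/(p-1)$, then both sides of \eqref{eq:main} are comparable to $p/(p-1)$, the constant in Doob's inequality.
\item The restriction $p\ge2$ in \cite{HNW} comes from the large radii, where that paper relies on an $\ell^2$ estimate from \cite{MSzW1}. We work directly on $\ell^p$ at all scales. We use neither the results of \cite{MSzW1,HNW} nor the sampling principle of \cite{MSW}.
\item Ionescu \cite{I} proved a restricted weak type estimate at $p_d$. Hughes \cite{H} pointed out that removing the restriction was the one possible improvement left in a fixed dimension. To the best of our knowledge Theorem \ref{thm:weak} is new for each $d\ge5$. We do not know the optimal growth in $d$ of its constant.
\item The finiteness of $\sup_d\mathcal C(p,\RR_+,B^2(d))$ for $p>1$, which answers a question of Stein, is due to \cite{HNW}; see also Jin and Su \cite{JS}. Theorem \ref{thm:ball} adds the optimal dependence on $p$.
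\end{enumerate}

\subsection{The continuous setting}
Dimension-free $L^p(\RR^d)$ bounds for the maximal function over Euclidean balls go back to Stein, see \cite{StStr}. For fixed $p$ the norms converge as $d\to\infty$ \cite{CW}, and the limit is $p/(p-1)$ \cite{CHMNW}. By \cite[Theorem 1]{KMPW} they never exceed their discrete counterparts. Hence Theorem \ref{thm:ball} bounds them by $Cp/(p-1)$ for all $p$ and $d$ simultaneously. This is the bound that a dimension-free weak type $(1,1)$ inequality would give. The latter inequality remains open; see \cite{WYZZZ} for recent progress.

\subsection{Overview of the proofs}
Throughout the paper we set
\[
p':=\frac p{p-1},\qquad K:=\frac d{p'},\qquad \eps:=10^{-3},\qquad K_0:=\min\{K,2+\eps\},
\]
and $\bS_1:=\{e^{j/\sqrt d}\colon j\in\NN_0\}$. Then $p>p_d$ means $K>2$, and
\begin{equation}\label{eq:K}
\frac d{K-2}=\frac{p\,p_d}{p-p_d},\qquad (p')^{1/p}\le p'\le2(p')^{1/p}.
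\end{equation}
The upper bounds for spheres will follow from a decomposition whose main term stays bounded slightly below $p_d$.

\begin{theorem}\label{thm:dec}
Let $d\ge5$. To each $f\in\ell^1(\ZZ^d)$ one can assign nonnegative functions $\mathcal Nf$ and $\mathcal E_sf\le\widetilde{\mathcal E}_sf$, $s\in\bS_1$, with $\widetilde{\mathcal E}_s$ sublinear, so that
\begin{equation}\label{eq:dec}
\sup_{t\in\sqrt{\NN}}|\mathcal A_t^df|\lesssim\mathcal Nf+\sup_{s\in\bS_1}\mathcal E_sf.
\end{equation}
Moreover, if $1<p\le9/5$ and $K\ge2-\eps$, then the following hold with absolute implied constants.
\begin{enumerate}[label*={\arabic*}.]
\item The main term satisfies
\begin{equation}\label{eq:N}
\|\mathcal Nf\|_p\lesssim p'\|f\|_p.
\end{equation}
\item The error terms satisfy
\begin{equation}\label{eq:E}
\|\mathcal E_sf\|_p\lesssim K^{-1}\sqrt d\,s^{2-K_0}\|f\|_p,\qquad
\|\widetilde{\mathcal E}_sf\|_p\lesssim K\sqrt d\,s^{2-K_0}\|f\|_p.
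\end{equation}
\end{enumerate}
\end{theorem}

As in \cite{MSW}, we write $\mathcal A_t^d$ as an integral of Gaussians with a quadratic phase. As in \cite{HNW,JS}, we choose their width near the saddle point and compare them with the maximal function of the discrete Gaussians. Dimension-free bounds for the latter were proved in \cite{MSzW2}. In Section \ref{sec:gauss} we obtain the constant $p'$ by constructing a dilation in the sense of Rota \cite{R}, although these Gaussians do not form a semigroup.

Section \ref{sec:single} contains two estimates at a single scale. The first dominates an oscillating Gaussian pointwise by a damped positive one, with an error that is small for large $K$. It is in the spirit of the anticoncentration of inner products in \cite{CR}. The second is an $\ell^p$ form of Weyl differencing. Summed over fractions, it gains a power over the triangle inequality thanks to the divisor bound; compare the use of Ramanujan sums in \cite{KLM}. This gain produces the exponent $1/p$ in \eqref{eq:main} and the weak type estimate.

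In Section \ref{sec:major} we pass from a bounded range of scales to all scales. To do so without losing in $p'$, we combine the random martingales of Naor and Tao \cite{NT} with an extrapolation argument of the type introduced by Yano \cite{Y}. Sections \ref{sec:dec} and \ref{sec:all} complete the proofs.

\section{Notation}

\subsection{Basic notation}
\begin{enumerate}[label*={\arabic*}.]
\item The constants $c,C>0$, and those implicit in $\lesssim$, $\simeq$ and $O(\cdot)$, are absolute. They depend on neither $d$ nor $p$. We assume $d\ge5$ unless stated otherwise.
\item For $u\in\RR$ let $\ee(u):=e^{2\pi iu}$, $\|u\|:=\operatorname{dist}(u,\ZZ)$ and $u_+:=\max\{u,0\}$. We write $\|f\|_p$ for the norm in $\ell^p(\ZZ^d)$, and $\hat f(\xi):=\sum_xf(x)\ee(-x\cdot\xi)$. By monotone convergence it suffices to consider $f\in\ell^1(\ZZ^d)$.
\item The letter $Q$ denotes an element of $\{2^n\colon n\in\NN_0\}$, and
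\[
\mathcal R_Q:=\{a/q\colon 1\le a\le q,\ (a,q)=1,\ Q\le q<2Q\},\qquad |\mathcal R_Q|\lesssim Q^2.
\]
\item We put $r_d(\la):=|S_{\sqrt\la}\cap\ZZ^d|$. For each fixed $d\ge5$ it is classical that $r_d(\la)\simeq_d\la^{d/2-1}$ for $\la\in\NN$, see \cite[Chapter 20]{IK}.
\end{enumerate}

\subsection{Gaussians}
For $s>0$ let $\bar s:=\max\{1,s\}$ and $\vartheta(s):=\sum_{x\in\ZZ}e^{-\pi x^2/s^2}$. Poisson summation gives $\vartheta(s)=s\vartheta(1/s)\simeq\bar s$. For $\alpha\in\RR$ define
\begin{gather*}
g_s(x):=\vartheta(s)^{-d}e^{-\pi|x|^2/s^2},\qquad T_{s,\alpha}f:=\big(g_s\,\ee(\alpha|\cdot|^2)\big)*f,\\
G_sf:=g_s*f,\qquad G_*f:=\sup_{s>0}G_s|f|.
\end{gather*}
Let $P_s(\la)$ be the mass that $g_s$ gives to $S_{\sqrt\la}$. By orthogonality,
\begin{equation}\label{eq:circle}
\mathcal A^d_{\sqrt\la}f=P_s(\la)^{-1}\int_0^1\ee(-\la\alpha)T_{s,\alpha}f\,d\alpha.
\end{equation}
We also set
\[
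D=D(s):=de^{-\pi/s^2},\qquad \sigma=\sigma(s):=\bar s^2\sqrt{D(s)}.
\]
For $s\ge1$ one has $D\simeq d$ and $\sigma\simeq\sqrt d\,s^2$. Finally, let $\bS_0:=\{s\in(0,1)\colon\sigma(s)\in\NN\}$ and $\bS:=\bS_0\cup\bS_1$. For $0<\gamma\le1$ and $u>0$ we have
\begin{equation}\label{eq:geom}
\sum_{s\in\bS_1,\,s\ge u}s^{-\gamma}\lesssim\gamma^{-1}\sqrt d\,u^{-\gamma},\qquad
\sum_{s\in\bS_1,\,s\le u}s^{\gamma}\lesssim\gamma^{-1}\sqrt d\,u^{\gamma}.
\end{equation}

\section{Discrete Gaussians and lattice points on spheres}\label{sec:gauss}

\subsection{A maximal inequality with Doob's constant}

\begin{theorem}\label{thm:doob}
For all $d\in\NN$ and $p\in(1,\infty)$ we have $\|G_*f\|_p\le p'\|f\|_p$.
\end{theorem}

\begin{proof}
\textbf{Step 1.} Let $d=1$. Put $\phi_s(v):=\sqrt2s^{-1}e^{-2\pi v^2/s^2}$ and $m_s(v):=\sum_{x\in\ZZ}\phi_s(v-x)$. Then
\[
k_s(x):=\int_\RR\frac{\phi_s(v)\phi_s(v-x)}{m_s(v)}\,dv
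\]
is a probability measure on $\ZZ$. We have $\phi_s(v)\phi_s(v-x)=s^{-1}e^{-\pi x^2/s^2}\phi_{s/\sqrt2}(v-x/2)$, and $m_s$ is $1$-periodic. So the ratio $k_s(x)/g_s(x)$ depends only on the parity of $x$, and for odd $x$ it equals
\[
b(s):=\vartheta(1/s)\int_\RR\frac{\phi_{s/\sqrt2}(v)}{m_s(v+1/2)}\,dv.
\]
Let $w:=e^{-\pi s^2/4}$. Poisson summation and Jacobi's triple product identity give
\[
m_s(v+1/2)=\sum_{n\in\ZZ}(-1)^nw^{2n^2}\ee(nv)=\prod_{l\ge1}(1-w^{4l})\big(1-w^{4l-2}\ee(v)\big)\big(1-w^{4l-2}\ee(-v)\big).
\]
Expand the reciprocal of each factor in a geometric series. Since $\int\phi_{s/\sqrt2}(v)\ee(nv)\,dv=w^{n^2}$ and $\vartheta(1/s)=\sum_nw^{4n^2}$, we find that $b(s)$ is a power series in $w$ with nonnegative coefficients and constant term $1$. Therefore $\eta(s):=1/b(s)$ lies in $(0,1]$ and is nondecreasing in $s$.

The function $g_s-\eta(s)k_s$ vanishes on the odd integers, is proportional to $g_s$ on the even ones, and has total mass $1-\eta(s)$. Writing $\Delta$ for the push-forward under $x\mapsto2x$, we obtain
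\begin{equation}\label{eq:rec}
g_s=\eta(s)k_s+(1-\eta(s))\Delta g_{s/2}.
\end{equation}
Let $U_0,U_1,\ldots$ be independent and uniform on $[0,1]$, and let $J(s):=\inf\{j\colon U_j\le\eta(2^{-j}s)\}$. Then $J(s)\in\NN_0\cup\{\infty\}$ is nonincreasing in $s$, and iterating \eqref{eq:rec} gives
\begin{equation}\label{eq:mixture}
g_s=\sum_{j\in\NN_0}\PP[J(s)=j]\,\Delta^jk_{2^{-j}s}+\PP[J(s)=\infty]\,\delta_0.
\end{equation}

\textbf{Step 2.} Now let $d$ be arbitrary, and let $J_1,\ldots,J_d$ be independent copies of $J$. Let $(B_s)_{s>0}$ be an independent Brownian motion in $\RR^d$, parametrized so that each coordinate of $B_s$ has density $\phi_s$. Take the product of this probability space with $\ZZ^d$ under counting measure, and call the new variable $X$. Let $\mathcal F_s$ be generated by the processes $J_i$, the variables $X+B_u$ for $u\ge s$, and the residues $X_i\bmod2^{J_i(s)}$. If $J_i(s)=\infty$, the residue means $X_i$ itself. The $\sigma$-algebras $\mathcal F_s$ decrease in $s$, and the measure is $\sigma$-finite on each of them.

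Given $\mathcal F_s$, the coordinates of $X$ are independent. The law of $X_i$ is proportional to $\phi_s(v_i-\cdot)$ restricted to the known residue class, where $v=X+B_s$. Draw $X'$ from this conditional law. By rescaling, given $X$ and $J_1(s),\ldots,J_d(s)$, the differences $X_i'-X_i$ are independent, with law $\Delta^jk_{2^{-j}s}$ if $J_i(s)=j<\infty$, and $\delta_0$ otherwise. Thus \eqref{eq:mixture} yields
\[
G_sf(X)=\EE\big[\EE[f(X)\mid\mathcal F_s]\bigm|X\big].
\]
Doob's inequality gives the claim for suprema over finite sets of $s$. The general case follows by monotone convergence and continuity in $s$.
\end{proof}

\subsection{Lattice points on spheres}

\begin{lemma}\label{lem:spread}
Let $\theta,\gamma\in\RR$. Among any $L\ge2$ consecutive integers, at least $L/4$ satisfy $\|\theta x+\gamma\|\ge\frac18\min\{1,L\|\theta\|\}$.
\end{lemma}

\begin{proof}
Assume $\theta\notin\ZZ$ and let $l:=\min\{\lfloor L/2\rfloor,\lfloor(2\|\theta\|)^{-1}\rfloor\}$. Then $\|l\theta\|\ge\frac14\min\{1,L\|\theta\|\}$. There are at least $L/2$ pairs $\{x,x+l\}$ in the given interval. Each contains a point with the required property, and each point lies in at most two pairs.
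\end{proof}

The next result is a local limit theorem. Related saddle point counts appear in \cite{NW,HNW}.

\begin{proposition}\label{prop:count}
There is an absolute $\la_0$ with the following property. For all $d\ge5$ and integers $\la\ge\la_0$ there is $s\in\bS$ such that $\la\simeq D(s)\bar s^2$ and $P_s(n)\gtrsim\sigma(s)^{-1}$ for all integers $n\in[\la-\bar s^2,\la]$.
\end{proposition}

\begin{proof}
Let $X$ have law $g_s$, and let $\varphi(\alpha):=\EE\,\ee(\alpha X_1^2)$.

\textbf{Step 1.} We show that
\begin{equation}\label{eq:char}
|\varphi(\alpha)|\le\exp\big(-ce^{-\pi/s^2}\min\{1,\bar s^4\|\alpha\|^2\}\big).
\end{equation}
With the one-dimensional $g_s$ we have
\[
1-|\varphi(\alpha)|^2\gtrsim\sum_{x,h\in\ZZ}g_s(x)g_s(x+h)\|\alpha(2xh+h^2)\|^2.
\]
For $s\le1$ the term $(x,h)=(0,1)$ gives \eqref{eq:char}. For $s>1$ keep the terms with $1\le x,h\le L:=2\lceil s\rceil$, whose weights are $\gtrsim L^{-2}$. Lemma \ref{lem:spread}, applied in $x$ and then in $h$, bounds the sum below by $c\min\{1,L^2\|2\alpha\|\}^2$. This suffices unless $\|\alpha\|>1/4$ and $L^2\|2\alpha\|\le1/10$. In that case $\|\alpha(2xh+h^2)\|\ge1/4$ for all odd $h$, and \eqref{eq:char} follows again.

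\textbf{Step 2.} We have $\EE X_1^{2l}\simeq e^{-\pi/s^2}\bar s^{2l}$ for $l=1,2,3$, and $\operatorname{Var}(X_1^2)\simeq e^{-\pi/s^2}\bar s^4$. So $|X|^2$ has mean $\mu(s)\simeq D\bar s^2$, standard deviation $v\simeq\sigma$, and Lyapunov ratio $O(D^{-1/2})$. In the formula
\[
vP_s(n)=\int_{|u|\le v/2}\varphi(u/v)^d\ee(-nu/v)\,du
\]
the integrand is bounded by $e^{-cu^2}$ for $|u|\le v/\bar s^2$, by \eqref{eq:char}. The remaining range occurs only when $s>1$. By Parseval's identity we then have
\[
\int_0^1|\varphi|^{10}\le\max_n\PP[X_1^2+\dots+X_5^2=n]\lesssim\max_n(1+n)^{3/2}e^{-\pi n/s^2}s^{-5}\lesssim s^{-2}.
\]
Hence for $d\ge10$ this range contributes $O(\sqrt d\,e^{-cd})$. Lyapunov's central limit theorem and dominated convergence now give
\begin{equation}\label{eq:llt}
vP_s(n)=(2\pi)^{-1/2}e^{-(n-\mu(s))^2/(2v^2)}+o(1)\quad\text{as }D\to\infty,
\end{equation}
uniformly in $d$, $s$ and $n$.

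\textbf{Step 3.} The derivative of $\mu$ with respect to $\pi/s^2$ is $-v^2$. Between consecutive points of $\bS$, the quantity $\sigma$ changes by a bounded factor and $\pi/s^2$ changes by $O(1/\sigma)$. So $\mu$ changes by $O(\sigma)$. Also $\mu(\min\bS)\lesssim1$. Thus for $\la\ge\la_0$ there is $s\in\bS$ with $\mu(s)\le\la\le\mu(s)+C\sigma(s)$. Since $D\gtrsim1$ on $\bS$, we get $\la\simeq D\bar s^2$, $\bar s^2\lesssim\sigma$ and $D\gtrsim\min\{d,\la\}$. Now \eqref{eq:llt} proves the claim for $d\ge d_0$, if the absolute constants $d_0$ and $\la_0$ are large enough. For $5\le d<d_0$ choose instead $s\in\bS_1$ with $\la/8\le s^2\le\la/2$, and use $r_d(n)\simeq n^{d/2-1}$.
\end{proof}

\section{General estimates for Gaussians with a quadratic phase}\label{sec:single}

\subsection{Reduction to product probability spaces}
Fix $s>0$. For $z\in(\frac12\ZZ)^d$ let $\nu_z(x):=N_z^{-1}e^{-2\pi|x-z|^2/s^2}$, with $N_z$ chosen to make $\nu_z$ a probability measure on $\ZZ^d$. Let $\varrho(z):=N_z^2\vartheta(s)^{-2d}$. The identity $2|x-z|^2+2|x'-z|^2=|x-x'|^2+|2z-x-x'|^2$ gives
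\[
g_s(x-x')=\sum_z\varrho(z)\nu_z(x)\nu_z(x').
\]
In particular $z\mapsto\varrho(z)\nu_z(x)$ is a product probability measure for each $x$, and
\[
T_{s,\alpha}f=\sum_z\varrho(z)\nu_z\,T^z_\alpha f,\qquad\text{where}\quad T^z_\alpha f(x):=\sum_{x'}\ee(\alpha|x-x'|^2)f(x')\nu_z(x').
\]
By Jensen's inequality and Fubini's theorem, for any functions $F_z$,
\begin{equation}\label{eq:jensen}
\Big\|\sum_z\varrho(z)\nu_zF_z\Big\|_p^p\le\sum_z\varrho(z)\|F_z\|^p_{L^p(\nu_z)},\qquad
\sum_z\varrho(z)\|f\|^p_{L^p(\nu_z)}=\|f\|_p^p.
\end{equation}
Let $X^1,\ldots,X^{2k}$ be independent with law $\nu_z$, and let $Y:=\sum_{i=1}^k(X^i-X^{k+i})$. Expanding the power and summing in $x$ first, we get
\begin{equation}\label{eq:moment}
\|T^z_\alpha f\|_{L^{2k}(\nu_z)}^{2k}\le\EE\Big[|\hat\nu_z(2\alpha Y)|\prod_{i=1}^{2k}|f(X^i)|\Big].
\end{equation}
The one-dimensional factors $\nu_{z_j}$ of $\nu_z$ satisfy
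\begin{equation}\label{eq:nuhat}
|\hat\nu_{z_j}(\theta)|\le e^{-c\bar s^2\|\theta\|^2},\qquad\text{provided that } s\ge1\text{ or }z_j\notin\ZZ.
\end{equation}
Indeed, in these cases $\nu_{z_j}\gtrsim1/L$ on $L=2\lceil s\rceil$ consecutive integers. So Lemma \ref{lem:spread} gives $1-|\hat\nu_{z_j}(\theta)|\gtrsim\min\{1,\bar s^2\|\theta\|^2\}$, which proves \eqref{eq:nuhat} when $\bar s\|\theta\|$ is bounded. Otherwise $s\ge1$, and we use the bound $|\hat\nu_{z_j}(\theta)|\lesssim e^{-s^2\|\theta\|^2}$ given by Poisson summation.

\subsection{Domination by a positive Gaussian}

\begin{proposition}\label{prop:mix}
There is an absolute $c_0>0$ such that the function
\[
R_{s,\alpha}f:=\big(|T_{s,\alpha}f|-2e^{-c_0\sigma(s)^2\|2\alpha\|^2}G_s|f|\big)_+
\]
satisfies $\|R_{s,\alpha}f\|_p\lesssim e^{-c\sqrt{D(s)/p'}}\|f\|_p$ for all $s>0$, $\alpha\in\RR$ and $1<p\le2$.
\end{proposition}

\begin{proof}
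We may assume $D\ge p'$. Let $\omega:=e^{-c_0\sigma^2\|2\alpha\|^2}$ and $F_z:=(|T_\alpha^zf|-2\omega\|f\|_{L^1(\nu_z)})_+$. Then $R_{s,\alpha}f\le\sum_z\varrho(z)\nu_zF_z$, and we shall apply \eqref{eq:jensen}.

Under the measure $z\mapsto\varrho(z)\nu_z(x)$ the events $\{z_j\notin\ZZ\}$ are independent, and each has probability
\[
\vartheta(s)^{-2}\Big(\sum_{n\in\ZZ}e^{-2\pi(n-1/2)^2/s^2}\Big)^2\gtrsim e^{-\pi/s^2}.
\]
Call $z$ good if at least $c_1D$ of its coordinates are not integers, where $c_1>0$ is small. By Chernoff's inequality the other $z$ have total mass at most $e^{-cD}$, for every $x$. Since $F_z\le\|f\|_{L^p(\nu_z)}$, they contribute at most $e^{-cD}\|f\|_p^p$ to $\sum_z\varrho(z)\|F_z\|_{L^p(\nu_z)}^p$.

Fix a good $z$. Let $k:=\lceil\sqrt{D/p'}\,\rceil$ and $b:=\min\{1,\sqrt k\,\bar s\|2\alpha\|\}$. If $z_j\notin\ZZ$, then \eqref{eq:nuhat} and $\EE Y_j^4\lesssim k^2\bar s^4$ give
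\[
\EE\|2\alpha Y_j\|^2\gtrsim1-|\hat\nu_{z_j}(2\alpha)|^{2k}\gtrsim b^2,\qquad \EE\|2\alpha Y_j\|^4\lesssim b^4.
\]
By the Paley--Zygmund inequality, $\PP[\|2\alpha Y_j\|\ge cb]\ge c$. The $Y_j$ are independent. So by Chernoff's inequality and \eqref{eq:nuhat}, outside an event of probability $e^{-cD}$ we have
\[
|\hat\nu_z(2\alpha Y)|\le e^{-cD\bar s^2b^2}\le e^{-cD}+\omega^{2k},
\]
if $c_0$ is small enough. We insert this into \eqref{eq:moment} and use H\"older's inequality on the exceptional event. Taking roots, we get
\[
A:=\|T_\alpha^zf\|_{L^{2k}(\nu_z)}\le\omega\|f\|_{L^1(\nu_z)}+2e^{-cD/(kp')}\|f\|_{L^p(\nu_z)}.
\]
Chebyshev's inequality gives $\|(|T_\alpha^zf|-2A)_+\|_{L^2(\nu_z)}\le2^{1-k}A$, and trivially $A\le\|f\|_{L^p(\nu_z)}$. Therefore
\[
\|F_z\|_{L^p(\nu_z)}\le\big(2^{1-k}+4e^{-cD/(kp')}\big)\|f\|_{L^p(\nu_z)}\lesssim e^{-c\sqrt{D/p'}}\|f\|_{L^p(\nu_z)},
\]
and \eqref{eq:jensen} finishes the proof.
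\end{proof}

\subsection{Weyl differencing on $\ell^p$}

\begin{proposition}\label{prop:weyl}
Let $1<p\le2$, $Q\le s$ and $|y|\le s/Q$, and put $\beta:=Q^{-1}(1+\sqrt{p'}|y|)^{-1}$. Then for $a/q\in\mathcal R_Q$ we have
\begin{equation}\label{eq:weyl1}
\|T_{s,a/q+y/s^2}f\|_p\le\min\{1,C(s^{-1}+\beta)\}^K\|f\|_p.
\end{equation}
Moreover, for any functions satisfying $|f_{a/q}|\le|f|$ we have
\begin{equation}\label{eq:weyl2}
\sum_{a/q\in\mathcal R_Q}\|T_{s,a/q+y/s^2}f_{a/q}\|_p\lesssim Q^2\big((C/s)^K+s^\eps Q^{1/p'-1/2}(C\beta)^K\big)\|f\|_p.
\end{equation}
\end{proposition}

\begin{proof}
Write $\alpha=a/q+y/s^2$, $f_\alpha=f_{a/q}$ and $m:=p'/2\ge1$. Let
\[
\kappa_\alpha(h):=\exp\Big(-cs^2\sum_{j=1}^d\|2\alpha h_j\|^2\Big),\qquad W(h):=(C/s)^de^{-\pi|h|^2/(2s^2)}.
\]
For suitable $c$ and $C$ we have $|\hat\nu_z(2\alpha h)|\le\kappa_\alpha(h)^2$ by \eqref{eq:nuhat}, and $\nu_z(x)\nu_z(x')\le W(x-x')^2$. With $F:=|f|\nu_z^{1/p}$, the case $k=1$ of \eqref{eq:moment} gives
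\[
\|T_\alpha^zf_\alpha\|_{L^2(\nu_z)}^2\le\sum_{x,x'}F(x)F(x')\big(\kappa_\alpha^2W^{1/m}\big)(x-x').
\]
Since $2/p+1/m=2$, Young's convolution inequality shows that, for any set of the $\alpha$'s,
\begin{equation}\label{eq:young}
\sum_\alpha\|T_\alpha^zf_\alpha\|_{L^2(\nu_z)}^2\le\Big\|\sum_\alpha\kappa_\alpha^2\Big\|_{L^m(W)}\|f\|_{L^p(\nu_z)}^2.
\end{equation}

\textbf{Step 1.} We claim that
\begin{equation}\label{eq:kappa}
\|\kappa_\alpha\|^m_{L^m(W)}\le\big(C(s^{-1}+\beta)\big)^d.
\end{equation}
By the product structure and the decay of $W$, it suffices to show that
\begin{equation}\label{eq:interval}
\sum_{h\in I\cap\ZZ}e^{-cms^2\|2\alpha h\|^2}\lesssim1+s\beta
\end{equation}
for every interval $I$ of length $s$. Let $q'\in\{q,q/2\}$ be the reduced denominator of $2a/q$, and split $I\cap\ZZ$ into classes modulo $q'$. On one class the points $2\alpha h$ form, modulo $1$, a progression with $O(s/Q)$ terms and step $2yq'/s^2$. Its length is at most $2/Q\le4/q'$. So the sum of $e^{-cms^2\|2\alpha h\|^2/2}$ over the class is at most
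\[
C\min\Big\{\frac sQ,\,1+\frac s{\sqrt m\,|y|Q}\Big\}\lesssim1+s\beta.
\]
The $q'$ progressions lie in the $q'$ translates, by multiples of $1/q'$, of a single arc of length at most $4/q'$. As $q'\le2s$, the maxima of $e^{-cms^2\|2\alpha h\|^2/2}$ over the classes add up to $O(1)$. This proves \eqref{eq:interval}.

Since $d/m=2K$ and $p\le2$, estimate \eqref{eq:weyl1} follows from \eqref{eq:young} for a single $\alpha$, \eqref{eq:kappa}, \eqref{eq:jensen} and the trivial bound $\|T_{s,\alpha}f\|_p\le\|f\|_p$.

\textbf{Step 2.} If $\beta\le s^{-1}$, then \eqref{eq:weyl2} follows from \eqref{eq:weyl1}. Assume $\beta>s^{-1}$. Let $Z$ be the set of $h$ such that every coordinate satisfies $h_j=0$ or $|h_j|>s^2$. Then $W(Z)\le(C/s)^d$, so
\[
\Big\|\ind{Z}\sum_\alpha\kappa_\alpha^2\Big\|_{L^m(W)}\lesssim Q^2(C/s)^{2K}.
\]
If $h\notin Z$, pick $j$ with $0<|h_j|\le s^2$. As $a$ runs modulo $q$, the point $2h_ja/q\bmod1$ takes at most $2s$ equally spaced values, each $(2h_j,q)$ times. The divisor bound now gives
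\[
\sum_\alpha\kappa_\alpha(h)\lesssim\sum_{q<2Q}(2h_j,q)\le2Q\sum_{l\mid2h_j}1\lesssim Qs^\eps.
\]
By H\"older's inequality and $\kappa_\alpha\le1$ we have $\sum_\alpha\kappa_\alpha^2\le(\sum_\alpha\kappa_\alpha^m)^{1/m}(\sum_\alpha\kappa_\alpha)^{1-1/m}$. Hence \eqref{eq:kappa} yields
\[
\Big\|\ind{Z^c}\sum_\alpha\kappa_\alpha^2\Big\|_{L^m(W)}\lesssim Q^{2/m}(C\beta)^{2K}(Qs^\eps)^{1-1/m}\le Q^2s^\eps Q^{2/p'-1}(C\beta)^{2K}.
\]
Let $B$ denote the expression in parentheses in \eqref{eq:weyl2}. We have shown that the right-hand side of \eqref{eq:young} is $O(Q^2B^2\|f\|^2_{L^p(\nu_z)})$. By H\"older's inequality in $\alpha$,
\[
\sum_\alpha\|T_\alpha^zf_\alpha\|^p_{L^p(\nu_z)}\lesssim Q^2B^p\|f\|^p_{L^p(\nu_z)}.
\]
Then \eqref{eq:jensen} gives $\sum_\alpha\|T_{s,\alpha}f_\alpha\|_p^p\lesssim Q^2B^p\|f\|_p^p$. One more application of H\"older's inequality proves \eqref{eq:weyl2}.
\end{proof}

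\begin{corollary}\label{cor:weyl}
In Proposition \ref{prop:weyl} assume also that $p\le9/5$ and $K\ge2-\eps$. Let
\[
\Lambda(s,Q,y):=Q^2s^{-K_0}+s^\eps Q^{-1/20}(1+\sqrt{p'}|y|)^{-3/2}.
\]
Then
\begin{align*}
\sum_{a/q\in\mathcal R_Q}\|T_{s,a/q+y/s^2}f_{a/q}\|_p&\lesssim\Lambda(s,Q,y)\|f\|_p,\\
\sum_{a/q\in\mathcal R_Q}\|R_{s,a/q+y/s^2}f\|_p&\lesssim K^{-2}\Lambda(s,Q,y)\|f\|_p.
\end{align*}
\end{corollary}

\begin{proof}
For $K\le6$ both bounds follow from \eqref{eq:weyl2}, because $2-K+1/p'-1/2\le\eps-1/18\le-1/20$. For $K>6$, estimate \eqref{eq:weyl1} gives $\|T_{s,\alpha}f\|_p\lesssim(s^{-1}+\beta)^6\|f\|_p$. The geometric mean of this and Proposition \ref{prop:mix} is $\|R_{s,\alpha}f\|_p\lesssim e^{-c\sqrt K}(s^{-1}+\beta)^3\|f\|_p$. It remains to note that $Q^2(s^{-1}+\beta)^3\lesssim\Lambda(s,Q,y)$.
\end{proof}

\section{Maximal estimates on the major arcs}\label{sec:major}

\subsection{A preparatory estimate}
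The right-hand side of the next inequality telescopes along a martingale.

\begin{lemma}\label{lem:extra}
Let $1<p\le2$ and $A>0$. Let $S$ be a sublinear operator with nonnegative values on a finite probability space. Suppose that $S1\le A$, and that $\|Sh\|_{L^r}\le r'A\|h\|_{L^r}$ for all $h$ and all $r\in[p,2]$. Then for $f\ge0$ we have
\[
\EE(Sf-3A\,\EE f)_+^p\lesssim p'A^p\big(\EE f^p-(\EE f)^p\big).
\]
\end{lemma}

\begin{proof}
We may assume $A=\EE f=1$. Let $\Phi(v):=v^p-1-p(v-1)$, so that $\EE\Phi(f)=\EE f^p-1$. Taylor's formula gives $\Phi(v)\gtrsim(p-1)(v-1)^2$ for $0\le v\le e^2$. For $v\ge e^2$ we have $v^{p-1}-1\ge2(p-1)$, and so
\[
\Phi(v)\ge\tfrac12v(v^{p-1}-1)\gtrsim v^p\min\{1,(p-1)\log v\}.
\]
Let $J$ be the least positive integer with $2^{-J}\le p-1$; then $2^J(p-1)\le2$. Partition the space into
\[
F_0:=\{f<e^2\},\qquad F_j:=\{2^j\le\log f<2^{j+1}\}\ \ (0<j<J),\qquad F_J:=\{\log f\ge2^J\}.
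\]
Put $f_j:=(f-1)\ind{F_j}$. Let $r_j:=1+2^{-j}$ for $j<J$ and $r_J:=p$. Then $r_j\in[p,2]$ and $(r_j')^{r_j}\lesssim2^j$. For $j\ge1$ we have $|f_j|^{r_j}\le e^2f^p$. So the bounds on $\Phi$ give $2^j|f_j|^{r_j}\lesssim p'\Phi(f)\ind{F_j}$ for every $j$. It follows that
\[
\EE(Sf_j-2^{-j})_+^p\le2^{j(r_j-p)}\EE(Sf_j)^{r_j}\lesssim2^j\EE|f_j|^{r_j}\lesssim p'\,\EE[\Phi(f)\ind{F_j}].
\]
Finally, $(Sf-3)_+^p\le(J+1)^{p-1}\sum_{j=0}^J(Sf_j-2^{-j})_+^p$ and $(J+1)^{p-1}\le4$.
\end{proof}

\subsection{The principal arc}

\begin{proposition}\label{prop:principal}
Let $1<p\le2$ and $y\in\RR$. Put $H:=d(1+|y|)$, $u:=1+\sqrt d\,|y|$ and
\[
\Omega(y):=u^{-5/4}+\ind{K<3/2}\,\frac{\log H}{\sqrt d\,\log(1+u)}.
\]
If $\mathbb I\subseteq[H^5,\infty)$ is contained in a dilate of $\bS_1$, then
\[
\big\|\sup_{s\in\mathbb I}|T_{s,y/s^2}f|\big\|_p\lesssim p'\,\Omega(y)\|f\|_p.
\]
\end{proposition}

\begin{proof}
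Write $T_s$, $R_s$ and $\Omega$ for $T_{s,y/s^2}$, $R_{s,y/s^2}$ and $\Omega(y)$. Note that $H^{-2}\le\Omega$. Let $L:=\lceil H^4\rceil$. For $k\in\NN$ let $\mathbb I_k:=\mathbb I\cap[L^k,L^{k+1})$ and $M_kf:=\sup_{s\in\mathbb I_k}|T_sf|$.

\textbf{Step 1.} We prove that
\begin{equation}\label{eq:local}
\|M_kf\|_r\lesssim r'\Omega\|f\|_r,\qquad r\in[p,2].
\end{equation}
Let $K_r:=d/r'\ge K$. We apply \eqref{eq:weyl1} on $\ell^r$ with $Q=1$; here $s^{-1}+\beta\lesssim\max\{1,\sqrt{K_r}\}/u$. If $K_r\le3$, we get $\|R_sf\|_r\lesssim u^{-K_r}\|f\|_r$. If $K_r>3$, the geometric mean with Proposition \ref{prop:mix} gives $\|R_sf\|_r\lesssim e^{-c\sqrt{K_r}}u^{-3/2}\|f\|_r$. Since $K_r(1+u)^{-K_r}\le1/\log(1+u)$, in all cases
\[
\|R_sf\|_r\lesssim\frac{r'}d\Big(u^{-3/2}+\frac{\ind{K<3/2}}{\log(1+u)}\Big)\|f\|_r.
\]
Now $M_kf\le2e^{-cdy^2}G_*f+\sum_{s\in\mathbb I_k}R_sf$, where $|\mathbb I_k|\lesssim\sqrt d\log H$ and $H\le du$. So Theorem \ref{thm:doob} yields \eqref{eq:local}.

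\textbf{Step 2.} We may assume that $f\ge0$ and that $\mathbb I_k=\emptyset$ for $k>k_0$. Choose $\omega$ uniformly at random in $[0,L^{k_0+3})^d\cap\ZZ^d$. Let $\mathsf E_l$ be the conditional expectation with respect to the partition of $\ZZ^d$ into the cubes $\omega+L^l(n+[0,1)^d)$, $n\in\ZZ^d$.

Let $s\in\mathbb I_k$, let $\psi_s$ be the kernel of $T_s$, and put $\tilde s:=(1+1/d)s$. Since $\vartheta(s)/s$ decreases, we have
\begin{equation}\label{eq:dom}
g_s(x)\lesssim e^{-3\xi^2}g_{\tilde s}(x),\qquad\text{where }\xi:=|x|/(s\sqrt d).
\end{equation}
Next, $\psi_s(x-v)=\psi_s(x)e^{(\pi-2\pi iy)w}$ with $w=(2x\cdot v-|v|^2)/s^2$. If $|v|\le\sqrt d\,L^{k-1}$, then $|w|\le(2\xi+1)d/L$. So \eqref{eq:dom} gives $|\psi_s(x-v)-\psi_s(x)|\lesssim H^{-3}g_{\tilde s}(x)$, and therefore
\[
|T_sf-T_s\mathsf E_{k-1}f|\lesssim H^{-3}G_*f.
\]
The same argument for the kernel $g_{\tilde s}$ gives $G_{\tilde s}\mathsf E_{k-1}f\lesssim G_*f$.

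Define $\widetilde M_k$ like $M_k$, but with the kernels truncated to $|x|\le L^{k+2}$. By \eqref{eq:dom}, the discarded part of $\psi_s$ is $O(H^{-2}g_{\tilde s})$. Hence $\widetilde M_k$ also satisfies \eqref{eq:local}, and
\begin{equation}\label{eq:trunc}
M_kf\le\widetilde M_k\mathsf E_{k-1}f+C\Omega\,G_*f.
\end{equation}
The sum of a summable kernel is bounded in modulus by the $\ell^2$ norm of its convolution operator. So the case $r=2$ of \eqref{eq:local} gives $\widetilde M_k1\lesssim\Omega$.

\textbf{Step 3.} Let $\mathcal I_k$ be the set of $x$ such that all lattice points within distance $L^{k+2}$ of $x$ lie in the same cube of side $L^{k+3}$ as $x$. On each such cube $\Box$, with normalized counting measure, the operator $Sh:=\ind{\mathcal I_k}\widetilde M_k(h\ind{\Box})$ satisfies the hypotheses of Lemma \ref{lem:extra} with $A=C\Omega$. We apply the lemma to $\mathsf E_{k-1}f$ and sum over the cubes. This gives
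\[
\big\|\ind{\mathcal I_k}\big(\widetilde M_k\mathsf E_{k-1}f-C\Omega\,\mathsf E_{k+3}f\big)_+\big\|_p^p\lesssim p'\Omega^p\big(\|\mathsf E_{k-1}f\|_p^p-\|\mathsf E_{k+3}f\|_p^p\big).
\]
The sum of the right-hand sides over $k$ is at most $4p'\Omega^p\|f\|_p^p$. Using \eqref{eq:trunc}, Theorem \ref{thm:doob} and Doob's inequality for $\sup_l\mathsf E_lf$, we get
\[
\big\|\sup_k\ind{\mathcal I_k}M_kf\big\|_p\lesssim p'\Omega\|f\|_p
\]
for every $\omega$. For fixed $x$ and $k\le k_0$ we have $\PP[x\in\mathcal I_k]\ge1-2d/L\ge1/2$, while $M_kf$ does not depend on $\omega$. Thus $\sup_k(M_kf)^p\le2\,\EE\sup_k\ind{\mathcal I_k}(M_kf)^p$ pointwise, and the proposition follows.
\end{proof}

\subsection{The remaining major arcs}
We now separate the arithmetic part of the operator, as in \cite{MSW}. An approximate factorization of the kernels is enough.

\begin{proposition}\label{prop:major}
Let $1<p\le9/5$, $K\ge2-\eps$, $y\in\RR$ and $H(Q,y):=dQ(1+|y|)$. Then
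\[
\sum_{a/q\in\mathcal R_Q}\Big\|\sup_{s\in\bS_1,\ s\ge H(Q,y)^{10}}|T_{s,a/q+y/s^2}f|\Big\|_p\lesssim p'Q^{-1/25}(1+\sqrt d\,|y|)^{-5/4}\|f\|_p.
\]
\end{proposition}

\begin{proof}
Let $\chi$ be the convolution of $g_{Q^2}$ with the uniform probability measure on $\{0,\ldots,q-1\}^d$. It gives mass $q^{-d}$ to each residue class modulo $q$. Let $V_{a/q}$ be convolution with $\chi(v)\ee(a|v|^2/q)$. This operator is an average of translates of $T_{Q^2,a/q}$, composed on both sides with multiplications by unimodular functions. So $\|V_{a/q}f\|_p\le\|T_{Q^2,a/q}f_{a/q}\|_p$ for some $f_{a/q}$ with $|f_{a/q}|=|f|$. Corollary \ref{cor:weyl} gives
\begin{equation}\label{eq:V}
\sum_{a/q\in\mathcal R_Q}\|V_{a/q}f\|_p\lesssim\Lambda(Q^2,Q,0)\|f\|_p\lesssim Q^{-1/25}\|f\|_p.
\end{equation}
Write $H=H(Q,y)$. For $s\ge H^{10}$ let $U_s$ be convolution with
\[
\vartheta(s/q)^{-d}e^{-\pi|x|^2/s^2}\ee(y|x|^2/s^2)\ind{q\ZZ^d}(x).
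\]
On each coset of $q\ZZ^d$ this is a copy of $T_{s/q,\,y/(s/q)^2}$, and $s/q\ge(d(1+|y|))^5$. By Proposition \ref{prop:principal} and \eqref{eq:V}, the desired estimate holds with $U_sV_{a/q}$ in place of $T_{s,a/q+y/s^2}$.

We compare the two kernels, first in dimension one. Let $\psi(x):=g_s(x)\ee(yx^2/s^2)$ for $x\in\RR$. The kernel of $U_sV_{a/q}$ is
\[
\gamma\,\ee(ax^2/q)\,q\sum_{v\equiv x\ (q)}\chi(v)\psi(x-v),\qquad\text{where }\gamma=\frac{\vartheta(s)}{q\vartheta(s/q)}=1+O(q/s).
\]
We have $q\sum_{x\in w+q\ZZ}|\psi'(x)|\lesssim(1+|y|)/s$ uniformly in $w\in\RR$. So the $\ell^1(\ZZ)$ distance from this kernel to $\ee(ax^2/q)\psi(x)$ is at most a constant times
\[
\frac qs+\sum_v\chi(v)\,q\sum_{x\equiv v\ (q)}|\psi(x-v)-\psi(x)|\lesssim\frac qs+\frac{1+|y|}s\sum_v|v|\chi(v)\lesssim\frac{(1+|y|)Q^2}s.
\]
In dimension $d$ both kernels are tensor powers of kernels of $\ell^1$ norm at most one. Their distance is therefore at most $d$ times larger, hence $O(H^2/s)$. By \eqref{eq:geom}, the sum of these errors over $s\ge H^{10}$ and $a/q\in\mathcal R_Q$ is $O(Q^2\sqrt d\,H^{-8})=O(H^{-5})$, which is acceptable.
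\end{proof}

\section{Proof of Theorem \ref{thm:dec}}\label{sec:dec}

We have $\int_0^1e^{-c_0\sigma^2\|2\alpha\|^2}d\alpha\lesssim\sigma^{-1}$. So \eqref{eq:circle} and Proposition \ref{prop:count} give
\[
\sup_{t\in\sqrt{\NN}}|\mathcal A_t^df|\lesssim\sum_{\la<\la_0}|\mathcal A^d_{\sqrt\la}f|+G_*f+\sup_{s\in\bS}\sigma(s)\int_0^1R_{s,\alpha}f\,d\alpha.
\]
Let $s\in\bS_1$. By Dirichlet's theorem every $\alpha$ has, modulo $1$, the form $a/q+y/s^2$ with $a/q\in\mathcal R_Q$, $Q\le s$ and $|y|\le s/Q$. We split according to whether $s\ge H(Q,y)^{10}$, and define
\begin{align*}
\mathcal N_0f&:=\sum_{\la<\la_0}|\mathcal A^d_{\sqrt\la}f|+G_*f+\sum_{s\in\bS_0}\sigma(s)\int_0^1R_{s,\alpha}f\,d\alpha,\\
\mathcal N_1f&:=\sqrt d\sum_Q\sum_{a/q\in\mathcal R_Q}\int_\RR\ \sup_{s\in\bS_1,\ s\ge H(Q,y)^{10}}|T_{s,a/q+y/s^2}f|\,dy,\\
\mathcal E_sf&:=\sqrt d\sum_{Q\le s}\sum_{a/q\in\mathcal R_Q}\int_{|y|\le s/Q}\ind{s<H(Q,y)^{10}}\,R_{s,a/q+y/s^2}f\,dy.
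\end{align*}
Define $\widetilde{\mathcal E}_sf$ like $\mathcal E_sf$, with $|T_{s,\alpha}f|$ in place of $R_{s,\alpha}f$. Then \eqref{eq:dec} holds with $\mathcal N:=\mathcal N_0+\mathcal N_1$.

\subsection{The main term estimate \eqref{eq:N}}
On $\bS_0$ the quantity $\sigma=\sqrt D$ takes distinct integer values. So Theorem \ref{thm:doob} and Proposition \ref{prop:mix} give
\[
\|\mathcal N_0f\|_p\lesssim\Big(p'+\sum_{j\in\NN}je^{-cj/\sqrt{p'}}\Big)\|f\|_p\lesssim p'\|f\|_p.
\]
Integrating the bound of Proposition \ref{prop:major} in $y$ and summing over $Q$, we get $\|\mathcal N_1f\|_p\lesssim p'\|f\|_p$.

\subsection{The error term estimate \eqref{eq:E}}
By Corollary \ref{cor:weyl} it suffices to show that
\[
\sum_{Q\le s}\int_{|y|\le s/Q}\ind{s<H(Q,y)^{10}}\,\Lambda(s,Q,y)\,dy\lesssim Ks^{2-K_0}.
\]
The first term of $\Lambda$ contributes at most $2\sum_{Q\le s}Qs^{1-K_0}\lesssim s^{2-K_0}$. In the second term we use $s^\eps\le s^{-\eps}H(Q,y)^{1/50}$. Its contribution is at most
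\[
s^{-\eps}d^{1/50}\sum_QQ^{1/50-1/20}\int_\RR\frac{(1+|y|)^{1/50}}{(1+\sqrt{p'}|y|)^{3/2}}\,dy\lesssim\frac{s^{-\eps}d^{1/50}}{\sqrt{p'}}\le\sqrt K\,s^{2-K_0}.
\]
This proves Theorem \ref{thm:dec}.\qed

\section{All together: proofs of the main results}\label{sec:all}

\subsection{The upper bound in Theorem \ref{thm:main}}
Let $p_d<p\le9/5$, so that $K>2$. By \eqref{eq:E} and \eqref{eq:geom},
\[
\big\|\sup_{s\in\bS_1}\mathcal E_sf\big\|_p\le\Big(\sum_{s\in\bS_1}\|\mathcal E_sf\|_p^p\Big)^{1/p}\lesssim\frac{\sqrt d}K\Big(\frac{\sqrt d}{K_0-2}\Big)^{1/p}\|f\|_p\lesssim p'\Big(\frac K{K-2}\Big)^{1/p}\|f\|_p.
\]
Together with \eqref{eq:dec}, \eqref{eq:N} and \eqref{eq:K}, this gives
\[
\mathcal C(p,\sqrt{\NN},S^{d-1})\lesssim\Big(\frac d{K-2}\Big)^{1/p}\simeq\Big(\frac p{p-p_d}\Big)^{1/p}.
\]
Since $p_d\le5/3$, the right-hand side is comparable to $1$ for $p\ge9/5$. This range follows by interpolation with $\ell^\infty(\ZZ^d)$.

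\subsection{The lower bounds in Theorems \ref{thm:main} and \ref{thm:ball}}
Let $d\in\NN$. Test $G_*$ on $\delta_0\otimes\ind{[-N,N]^{d-1}}$ and let $N\to\infty$. This bounds its norm below by the $\ell^p(\ZZ)$ norm of the one-dimensional function $\sup_sg_s(x)\gtrsim(1+|x|)^{-1}$. So the norm of $G_*$ is $\gtrsim(p')^{1/p}\simeq p'$. Each $G_s$ is a convex combination of ball averages, which proves the lower bound in Theorem \ref{thm:ball}.

Ball averages are convex combinations of spherical averages and the identity. Hence for $d\ge5$ we also have $\mathcal C(p,\sqrt{\NN},S^{d-1})\gtrsim p'$. This is the lower bound in \eqref{eq:main} when $K\ge3$ or $p\ge2$.

Let $2<K<3$ and $p<2$. Testing on $\delta_0$ gives $\mathcal C(p,\sqrt{\NN},S^{d-1})^p\ge\sum_{\la\in\NN}r_d(\la)^{1-p}$. For $N=2^kd$ with $k\in\NN_0$ we have
\[
\sum_{\la\le2N}r_d(\la)\le e^{2\pi d}\vartheta(2^{k/2})^d\le(C2^{k/2})^d.
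\]
Jensen's inequality and $d(p-1)=Kp$ then give
\[
\sum_{N<\la\le2N}r_d(\la)^{1-p}\ge N^p(C2^{k/2})^{-Kp}\gtrsim d\,2^{-k(K-2)}.
\]
The sum over $k$ is $\gtrsim d/(K-2)$. In view of \eqref{eq:K}, Theorem \ref{thm:main} is proved.\qed

\subsection{Proof of Theorem \ref{thm:weak}}
Since $p_d'=d/2$, estimate \eqref{eq:N} handles $\mathcal Nf$. Define $p_\pm$ by $d/p_\pm'=2\pm\eps$. Then $p_\pm\le9/5$ and $p_\pm\mp\eps p_\pm/(d-2)=p_d$. By \eqref{eq:E}, the norm of $\widetilde{\mathcal E}_s$ on $\ell^{p_\pm}(\ZZ^d)$ is $O(\sqrt d\,s^{\mp\eps})$. For each $s$ split $f$ at the height $s^{d-2}$. Chebyshev's inequality and \eqref{eq:geom} give
\begin{align*}
\Big|\Big\{\sup_{s\in\bS_1}\widetilde{\mathcal E}_sf>\sqrt d\Big\}\Big|
&\lesssim\sum_x\Big(\sum_{s^{d-2}<|f(x)|}s^{\eps p_-}|f(x)|^{p_-}+\sum_{s^{d-2}\ge|f(x)|}s^{-\eps p_+}|f(x)|^{p_+}\Big)\\
&\lesssim\sqrt d\,\|f\|_{p_d}^{p_d}.
\end{align*}
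By homogeneity, $\|\sup_s\widetilde{\mathcal E}_sf\|_{\ell^{p_d,\infty}(\ZZ^d)}\lesssim d\|f\|_{p_d}$. The theorem now follows from \eqref{eq:dec}.\qed

\subsection{The upper bound in Theorem \ref{thm:ball}}
For $d\le4$ this follows from the classical weak type $(1,1)$ inequality and interpolation. For $d\ge5$ it follows from Theorem \ref{thm:main} if $K\ge3$ or $p\ge2$. So assume $d\ge5$, $p<2$ and $K<3$, and let $f\ge0$.

The squared radii $\la\le Cd$ contribute $O(d)=O(p')$ by the triangle inequality. For larger $\la$, the parameter $s$ from Proposition \ref{prop:count} lies in $\bS_1$, and
\[
\sum_{n\le\la}r_d(n)\ge\sum_{\la-s^2\le n\le\la}P_s(n)\vartheta(s)^de^{\pi n/s^2}\gtrsim d^{-1/2}\vartheta(s)^de^{\pi\la/s^2}.
\]
Let $F(v):=(\sin(\pi v)/(\pi v))^2$ and $\Psi(v):=F(v)+F(v+1/2)$. Then $\Psi(v)\gtrsim e^{\pi v}\ind{v\le0}$, and the Fourier transform of $\Psi$ is bounded and supported in $[-1,1]$. The kernel of the average over the ball of radius $\sqrt\la$ is thus at most $C\sqrt d\,g_s(x)\Psi((|x|^2-\la)/s^2)$. By Fourier inversion it suffices to prove that
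\[
\sqrt d\int_{-1}^1\big\|\sup_{s\in\bS_1}|T_{s,y/s^2}f|\big\|_p\,dy\lesssim p'\|f\|_p.
\]
For $s\ge(2d)^5$ this follows from Proposition \ref{prop:principal}, because
\[
\sqrt d\int_{-1}^1\Omega(y)\,dy\lesssim1+\int_0^1\frac{\log d}{\log(2+\sqrt d\,y)}\,dy\lesssim1.
\]
For $s<(2d)^5$ we use \eqref{eq:weyl1} with $Q=1$. Since $p'>d/3$, it gives
\[
\int_{-1}^1\|T_{s,y/s^2}f\|_p\,dy\lesssim\Big(s^{-K}+\int_0^1(\sqrt d\,y)^{-K/6}dy\Big)\|f\|_p\lesssim s^{-K/60}\|f\|_p.
\]
By \eqref{eq:geom} we have $\sqrt d\sum_{s\in\bS_1}s^{-K/60}\lesssim d/K=p'$, which completes the proof.\qed

\end{document}
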